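\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=15cm,top=3cm,bottom=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\A}{\mathsf{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\var}{\mathrm{var}}

\begin{document}

\title[Generic non-uniqueness]{Generic non-uniqueness for chains with
complete connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask how common phase transitions are among chains with complete
connections. Fix a rate $v_n\to0$, and equip the regular $g$-functions whose
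variations are $O(v_n)$ with the corresponding Lipschitz norm. If
$\sqrt n\,v_n\to0$, each of them is known to specify a unique stationary
process. We show that if $\sqrt n\,v_n\to\infty$, under mild conditions on
$v$, then non-uniqueness holds on an open and dense set. A generic
$g$-function even has a continuum of ergodic phases, and no modification of
finite range, however large, restores uniqueness. At the rate $n^{-1/2}$,
uniqueness and non-uniqueness both occur on open sets.
\end{abstract}

\maketitle

\section{Introduction}

Let $Z=(Z_t)_{t\in\Z}$ be a stationary process with values in a finite
alphabet $\A$, $|\A|\ge2$. We describe it by the law of its present given its
past. A \emph{past} is a sequence $z=(z_1,z_2,\dots)\in\A^\N$, in which $z_1$
is the most recent letter. A \emph{$g$-function} is a measurable map
$g:\A\times\A^\N\to[0,1]$ with $\sum_\alpha g(\alpha|z)=1$ for all $z$. The
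process is \emph{specified by} $g$, and is called a \emph{chain with complete
connections} \cite{DoF}, if
\[
P(Z_t=\alpha\,|\,Z_{t-1},Z_{t-2},\dots)=g(\alpha|Z_{t-1},Z_{t-2},\dots)
\quad\text{a.s.}
\]
We write $\cM(g)$ for the set of laws of the stationary processes specified by
$g$, and say that $g$ has a \emph{phase transition} if $\cM(g)$ has more than
one element.

For a real function $f$ on $\A\times\A^\N$, let $\var_n(f)$ be the supremum of
$|f(\alpha|z)-f(\alpha|z')|$ over all letters $\alpha$ and all pasts $z,z'$
that agree in their first $n$ coordinates. A $g$-function is \emph{regular} if
\begin{enumerate}
\item $\inf g>0$, and
\item $\var_n(g)\to0$ as $n\to\infty$.
\end{enumerate}

For regular $g$ the set $\cM(g)$ is not empty, and it is a single point if the
variations decay fast enough. Doeblin and Fortet \cite{DoF} proved this for
summable variations, Johansson and \"Oberg \cite{JO} for square summable ones,
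and Johansson, \"Oberg and Pollicott \cite{JOP} for
$\var_n(g)=o(n^{-1/2})$. Berger, Conache, Johansson and \"Oberg \cite{BCJO}
showed that a regular $g$ specifies a unique process as soon as
\begin{equation}\label{eq:BCJO}
\limsup_{n\to\infty}\sqrt n\,\var_n(\log g)<2\,.
\end{equation}

Phase transitions, on the other hand, are known through a few special
constructions. The first is due to Bramson and Kalikow \cite{BK}, and Hulse
\cite{Hu06} gave another. Berger, Hoffman and Sidoravicius \cite{BHS} built,
for each $p>2$, an example with $\sum_n\var_n(g)^p<\infty$.

These examples are delicate. Friedli \cite{Fr} observed that the
Bramson--Kalikow transition is sensitive to the behavior of its majority rule
at the origin. Dias and Friedli \cite{DF} proved that in the model of
\cite{BHS}, a majority rule that is Lipschitz near the origin always gives
uniqueness, however slowly the variations decay. This suggests that
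non-uniqueness is an accident, which a small change of $g$ should remove. The
Gibbs phase rule of equilibrium statistical mechanics points the same way.

In this paper we show that the opposite is true. Among the $g$-functions with
variations $O(v_n)$, where $v_n$ is any reasonably regular rate slower than
$n^{-1/2}$, \emph{those with a phase transition contain an open and dense set}.
For instance, if the variations are only required to be $O(n^{-s})$, then
uniqueness always holds for $s>\frac12$, and is exceptional for
$0<s<\frac12$. We also show that a phase transition of an attractive
$g$-function is never stable. The precise statements are at the end ofSection~\ref{sec:model}, after the construction on which they rest.

We mention some related work, and the ideas that we borrow. Coexistence of
phases that survives small changes of the transition probabilities was found
for cellular automata by Toom \cite{Toom} and, in one dimension, by G\'acs
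\cite{Gacs}. Sending weak signals on a hierarchy of scales is the idea of
\cite{BK,BHS}. Letting a sender transmit the receiver's current error goes
back to Schalkwijk and Kailath \cite{SK}. Random codes that resist a jammer,
and the use of doubly exponential bounds to fix one such code, come from the
theory of arbitrarily varying channels \cite{BBT,Ahl}.

\subsection{Spaces considered}

A \emph{rate} is a non-increasing sequence $v=(v_n)_{n\ge1}$ of positive
numbers. It is \emph{admissible} if, for some $\rho\in(0,1)$,
\begin{equation}\label{eq:adm}
v_{2n}\ge\rho\,v_n\ \text{ for all }n,\qquad\text{and}\qquad
\lim_{n\to\infty}\frac{v_{\lceil\exp\sqrt n\,\rceil}}{v_n}=0\,.
\end{equation}
The first condition excludes sudden drops, and the second excludes only
extremely slow decay. Rates equal for large $n$ to $n^{-s}$,
$n^{-1/2}(\log n)^p$, $(\log n)^{-p}$ or $1/\log\log n$, with $s,p>0$, are all
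admissible. Put
\[
\|f\|_v:=\sup|f|+\sup_{n\ge1}\frac{\var_n(f)}{v_n}\,,\qquad
|f|_v:=\limsup_{n\to\infty}\frac{\var_n(f)}{v_n}\,.
\]
Let $\cG_v$ be the set of regular $g$-functions with $\|g\|_v<\infty$, with the
distance given by $\|\cdot\|_v$. It is an open subset of a closed affine
subspace of a Banach space, so Baire's theorem applies to it. A subset is
\emph{residual} if it contains a countable intersection of open dense sets.

\subsection{Passing a number from scale to scale}

Roughly speaking, the model of \cite{BHS} works as follows. At scale $k$ the
letters receive a small bias $h_k$. Its sign is recovered by averaging over
$L_k$ steps and is handed to the scale below. This has two weaknesses. A single
misread sign is inherited by all lower scales, so the error probabilities must
be summable, which fails if $h_k^2L_k$ grows slowly. Also, any perturbation of
$g$ larger than $h_k$ can drown the signal.

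To remove the first weakness, we let scale $k$ hold a real number $T_k$ instead
of a sign. The signal of scale $k$ is the difference $T_{k+1}-T_{k-1}$,
truncated to $[-1,1]$, and $T_k$ is obtained by adding what is read to an
average of $T_{k-1}$. In the two phases, $T_k$ tends linearly to $+\infty$ or
to $-\infty$. A misreading costs only a bounded amount, so it is enough that
errors have a small fixed probability.

To remove the second, we multiply the signal by a \emph{code}, a randomly
chosen function of the last $L_k$ letters. A $g$-function fixed before the code
is drawn is almost orthogonal to it. A perturbation chosen afterwards can only
imitate the code by looking far into the past, and then its effect is bounded
by its variation.

\section{The model}\label{sec:model}

Fix an admissible rate $v$ and a number $b>0$ such that
\begin{equation}\label{eq:b}
b\,\liminf_{n\to\infty}\sqrt n\,v_n>24\,.
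\end{equation}
Choose an integer $L_1$, as large as we like, with $v_{L_1}\le\frac12$ and
$b\,v_{L_1}\le\frac12$. Define the scales and the amplitudes by
\[
L_{k+1}:=\min\{n\ge4L_k:\ v_n\le\tfrac12v_{L_k}\}\,,\qquad h_k:=b\,v_{L_k}\,.
\]
Either $L_{k+1}=4L_k$, or $v_{L_{k+1}-1}>\frac12v_{L_k}$. In both cases
\eqref{eq:adm} gives
\begin{equation}\label{eq:scales}
\tfrac12\rho^2h_k\le h_{k+1}\le\tfrac12h_k\,.
\end{equation}
By \eqref{eq:b}, we have $h_k^2L_k\ge576$ for all large $k$.

A \emph{code} at scale $k$ is a map $c_k:\A^{L_k}\to\{-1,+1\}$. The values of
all the codes are drawn independently and uniformly. Once drawn, they are part
of the definition of a deterministic $g$-function.

Call two of the letters $+$ and $-$. Let $e(+)=1$, $e(-)=-1$, and $e(\alpha)=0$
for the other letters. If $F$ is a function of the past, we write
$F(t):=F(Z_{t-1},Z_{t-2},\dots)$. We regard $c_k$ as a function of the past, by
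setting $c_k(t):=c_k(Z_{t-L_k},\dots,Z_{t-1})$.

\subsection{The definition of $T_k$ and $\Delta$}

Let $\varphi(x):=\max\{-1,\min\{x,1\}\}$.

\begin{definition}\label{def:main}
Put $T_0:=0$ and, for $k\ge1$,
\begin{align}
Y_k(t)&:=\frac1{2h_kL_k}\sum_{s=t-L_k}^{t-1}c_k(s)\,e(Z_s)\,,\label{eq:Y}\\
T_k(t)&:=\frac1{L_k}\sum_{s=t-L_k}^{t-1}T_{k-1}(s-2L_k)+\varphi(Y_k(t))\,,
\label{eq:T}\\
S_k(t)&:=\varphi\bigl(T_{k+1}(t-2L_k)-T_{k-1}(t-2L_k)\bigr)\,.\label{eq:S}
\end{align}
These are functions of the past. The perturbation is
\[
\Delta(\alpha|z):=e(\alpha)\sum_{k\ge1}h_k\,c_k(z)\,S_k(z)\,.
\]
\end{definition}

Thus $S_k$ is the signal sent at scale $k$, and $Y_k$ is its reading. There is
no circularity: $T_k$ is built from the letters and from $c_1,\dots,c_k$, and
the signals do not enter its definition.

We also need boundary conditions at a large scale $N$. For $\tau=(\pm,N)$, let
$S_k^\tau$ be equal to $S_k$ if $k<N$, to $\pm1$ if $k=N$, and to $0$ if $k>N$.
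Define $\Delta^\tau$ as $\Delta$, with $S_k^\tau$ in place of $S_k$. For
$\tau=\infty$, put $S_k^\tau:=S_k$ and $\Delta^\tau:=\Delta$. Note that
$\sum_\alpha\Delta^\tau(\alpha|z)=0$. The next lemma is proved in
Appendix~\ref{app:var}.

\begin{lemma}\label{lem:var}
For every choice of the codes and every $\tau$, we have $|T_k|\le k$, the
function $T_k$ depends on the last $4L_k$ letters only, and $S_k^\tau$ on the
last $5L_{k+1}$ letters only. Moreover, with $C:=9\rho^{-5}$,
\[
\sup|\Delta^\tau|\le2h_1\,,\qquad\|\Delta^\tau\|_v\le Cb\,,\qquad
\sup|\Delta^{\pm,N}-\Delta|\le3h_N\,.
\]
\end{lemma}

We will show that for any given $g\in\cG_v$ and almost every choice of the
codes, all the $g$-functions close to $g+\Delta$ have a phase transition.

\subsection{Non-uniqueness is generic above the critical rate}

When $\sqrt n\,v_n\to\infty$, condition \eqref{eq:b} holds for every $b>0$, so
that $\Delta$ can be made arbitrarily small. This leads to our main result.

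\begin{theorem}\label{thm:generic}
Let $v$ be an admissible rate with $\sqrt n\,v_n\to\infty$.
\begin{enumerate}
\item\label{it:open} There is an open and dense subset of $\cG_v$ all of whose
elements have a phase transition.
\item\label{it:large} For a residual set of $g\in\cG_v$, every regular
$g$-function $G$ with $\var_n(G-g)=o(v_n)$ has a phase transition.
\item\label{it:cont} For a residual set of $g\in\cG_v$, the set of ergodic
elements of $\cM(g)$ has no isolated point for the weak topology, and has the
cardinality of the continuum.
\end{enumerate}
\end{theorem}

In item \eqref{it:large} the difference $G-g$ need not be small. It can be any
function of finitely many letters for which $G$ is still a regular
$g$-function.

\begin{remark}
The topology matters. The $g$-functions that specify a unique process form a
$G_\delta$ set, by fact (F1) of Appendix~\ref{app:facts}, and this set contains
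the regular $g$-functions of finite range. These are dense for the uniform
norm, so uniqueness is generic for that norm (see also \cite{PPW}). For the
same reason it is generic in the subspace $\{|g|_v=0\}$, which is closed and
nowhere dense in $\cG_v$.
\end{remark}

\begin{remark}
The elements of $\cM(g)$ are the equilibrium states of the potential $\log g$
\cite{Led}. In the Banach space of \emph{all} potentials with finite norm
$\|\cdot\|_v$, a generic potential has a unique equilibrium state. This follows
in the usual way from the convexity of the pressure \cite{Ruelle}.
Theorem~\ref{thm:generic} shows that the normalization
$\sum_\alpha g(\alpha|z)=1$ reverses this form of the Gibbs phase rule.
\end{remark}

\subsection{The critical rate}

At the rate $n^{-1/2}$ the constant $b$ cannot be taken small, and neither
behavior is generic.

\begin{theorem}\label{thm:critical}
Let $v_n=n^{-1/2}$. Every $g\in\cG_v$ is at distance at most $1300$ from an
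interior point of the set of $g$-functions with a phase transition. On the
other hand, every regular $g$-function of finite range is an interior point of
the set where uniqueness holds.
\end{theorem}

The second assertion is a direct consequence of \eqref{eq:BCJO}. The first
provides open sets of examples with $\var_n(g)=O(n^{-1/2})$, the order asked
about in \cite{BCJO}. We have not tried to optimize the constant. Together with
the uniqueness theorem of \cite{JOP}, the two theorems give the following
picture.

\begin{corollary}
Let $v$ be admissible, and assume that $\sqrt n\,v_n\to\kappa\in[0,\infty]$.
The set of $g\in\cG_v$ with a phase transition is empty if $\kappa=0$. It has
non-empty interior, but is not dense, if $0<\kappa<\infty$. It contains an open
dense set if $\kappa=\infty$.
\end{corollary}

\subsection{Uniqueness for attractive $g$-functions}

Let $\A=\{+,-\}$. A $g$-function is \emph{attractive} if $g(+|z)$ is
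non-decreasing in each coordinate of $z$. The examples of \cite{BK,Hu06} are
attractive, and so is that of \cite{BHS} once its environment is fixed.

\begin{theorem}\label{thm:attr}
Let $g$ be regular and attractive. For $|\theta|<\inf g$, let
$g_\theta(\alpha|z):=g(\alpha|z)+\theta e(\alpha)$. Then $g_\theta$ specifies a
unique stationary process for all but countably many $\theta$.
\end{theorem}

So the open set of Theorem~\ref{thm:generic} contains no attractive
$g$-function. The proof is a short monotone coupling, of the kind used in
\cite{Hu91}. We include it for contrast and do not claim that it is new.

\medskip
In Section~\ref{sec:codes} we show that the signals are read correctly with
high probability, uniformly over the perturbations of $g+\Delta$. In
Section~\ref{sec:proofs} we construct the two phases and prove
Theorems~\ref{thm:generic} and~\ref{thm:critical}. Theorem~\ref{thm:attr} is
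proved in Section~\ref{sec:attr}.

\section{The codes and their properties}\label{sec:codes}

In this section $g\in\cG_v$ is fixed. When a scale $k$ is under discussion we
write $L:=L_k$ and $h:=h_k$. For a $g$-function $Q$ and a past $y$, let $P_y^Q$
be the law of the \emph{path} $(Z_0,\dots,Z_{2L-1})$ generated by $Q$ when
$(Z_{-1},Z_{-2},\dots)=y$. The event that the signal is misread is
\[
E_k^\tau:=\Bigl\{\Bigl|Y_k(2L)-\frac1L\sum_{s=L}^{2L-1}S_k^\tau(s)\Bigr|
>\frac14\Bigr\}\,.
\]
Because of the delay in \eqref{eq:S}, the numbers $S_k^\tau(s)$ in this sum are
determined by the $5L_{k+1}$ most recent letters of $y$. The reading $Y_k(2L)$
depends on the path only.

\begin{proposition}\label{prop:read}
For almost every choice of the codes, and every $\eta>0$, there is $r>0$ with
the following property. Let $G$ be a $g$-function such that
\begin{equation}\label{eq:G}
G\ge\eta\qquad\text{and}\qquad|G-g-\Delta|_v<r\,.
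\end{equation}
Then there is $k_0$ such that, for all $N\ge k>k_0$ and $\tau=(\pm,N)$, the
function $G^\tau:=G-\Delta+\Delta^\tau$ is a regular $g$-function, and
\[
\sup_yP_y^{G^\tau}(E_k^\tau)\le e^{-15}\,.
\]
\end{proposition}

The difficulty is that $G$ is chosen after the codes. We first prove the bound
for a finite family of chains, and then compare $G^\tau$ with one of them.

It is enough to treat each $\eta\in\{\frac12,\frac13,\dots\}$ separately. Fix
such an $\eta$, put $q:=1-\eta/4$, and define $\gamma\in(0,1)$ by
$|\A|^\gamma=q^{-1/8}$. At scale $k$, let
\[
m:=\lfloor\gamma L\rfloor\,,\qquad L':=\lceil\exp\sqrt L\,\rceil\,.
\]

\subsection{Reference chains}

Fix all the codes except $c_k$. A \emph{reference triple} $(\tau,w,y)$ at scale
$k$ consists of the following.
\begin{itemize}
\item A boundary condition $\tau$, equal to $\infty$ or to $(\pm,N)$ with
$k\le N\le2k$.
\item A function $w:\A\times\A^\N\to[-3,3]\cap L^{-1}\Z$ that depends on the
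past through its $m$ most recent letters, with $\sum_\alpha w(\alpha|z)=0$.
\item A past $y$ with $y_i=+$ for all $i>L'$.
\end{itemize}
We require that
\begin{equation}\label{eq:Q}
Q:=g+\Delta^\tau+w\ \ge\ \eta/4\qquad\text{for every value of }c_k\,.
\end{equation}
Then $Q$ is a $g$-function, and it gives each letter probability at most $q$.
For large $k$, the number of reference triples is at most
\begin{equation}\label{eq:count}
(2k+3)\,(6L+1)^{|\A|^{m+1}}\,|\A|^{L'}\le\exp\bigl(q^{-L/7}\bigr)\,.
\end{equation}

The code $c_k$ enters only the terms of $\Delta^\tau$ of index at least $k-1$.
Hence, by \eqref{eq:scales},
\begin{equation}\label{eq:change}
\text{changing }c_k\text{ changes }\Delta^\tau\text{ by at most }4h_{k-1}\,.
\end{equation}

\subsection{Averaging over the code}

Fix a reference triple. For every integer $s<2L$, let
$u_s:=(Z_{s-L},\dots,Z_{s-1})$, so that $c_k(s)=c_k(u_s)$. Let $\cU$ be the set
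of words of $\A^L$ whose first $\lfloor L/2\rfloor$ letters appear
consecutively somewhere in $(\dots,Z_{-2},Z_{-1})$. This set depends on $y$
only, and its words have at most $L'+1$ different beginnings of length
$\lfloor L/2\rfloor$. Moreover,
\begin{equation}\label{eq:U}
u_s\in\cU\qquad\text{for all }s\le L/2\,.
\end{equation}
We fix the values of $c_k$ on $\cU$, and consider
\[
\Phi:=P_y^Q(E_k^\tau)
\]
as a function of the remaining values, which are independent fair signs. The
meaning of ``large $k$'' below does not depend on the triple or on the values
that have been fixed.

\begin{lemma}\label{lem:mean}
For large $k$, the mean of $\Phi$ is at most $2e^{-h^2L/8}+q^{L/12}$.
\end{lemma}

\begin{proof}
Draw the remaining values of $c_k$, and then draw the path according to
$P_y^Q$. Let $\mathcal H_s$ be generated by the letters $Z_{s'}$ and the signs
$c_k(u_{s'})$ with $s'<s$. By Definition~\ref{def:main}, the law with which
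$Z_s$ is drawn has the form
\[
Q_s(\alpha)+e(\alpha)\,h\,c_k(u_s)\,S_k^\tau(s)\,,
\]
where $Q_s$ and $S_k^\tau(s)$ are $\mathcal H_s$-measurable. In particular, the
probability of the letters before time $s$ depends on the code only through the
signs $c_k(u_{s'})$ with $s'<s$.

Call $s$ \emph{fresh} if $u_s\notin\cU$ and $u_s\ne u_{s'}$ for all
$0\le s'<s$. This event is in $\mathcal H_s$. By the previous paragraph and
\eqref{eq:U}, if $s$ is fresh then $c_k(u_s)$ is a fair sign given
$\mathcal H_s$. Since $\sum_\alpha e(\alpha)^2=2$, the variables
\[
X_s:=1_{\{s\text{ is fresh}\}}\bigl(c_k(u_s)e(Z_s)-2hS_k^\tau(s)\bigr)\,,
\qquad L\le s<2L\,,
\]
are martingale differences. Given $\mathcal H_s$, each lies in an interval of
length $2$. By the Azuma--Hoeffding inequality, $|\sum_sX_s|>hL/2$ has
probability at most $2e^{-h^2L/8}$. If all the times $L\le s<2L$ are fresh,
this event is exactly $E_k^\tau$.

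It remains to bound the probability that some $s\in[L,2L)$ is not fresh. All
the letters of $u_s$ belong to the path. Therefore $u_s\in\cU$ has probability
at most $(L'+1)q^{\lfloor L/2\rfloor}$. For $s'<s$, the equality $u_s=u_{s'}$
requires each of these $L$ letters to repeat a prescribed earlier letter, which
has probability at most $q^L$. The total is at most
$L(L'+1)q^{\lfloor L/2\rfloor}+2L^2q^L$, which is less than $q^{L/12}$ for
large $k$.
\end{proof}

\subsection{One code for all the reference chains}

\begin{lemma}\label{lem:good}
Almost surely, for all large $k$ and all reference triples at scale $k$,
\begin{equation}\label{eq:good}
P_y^Q(E_k^\tau)\le2e^{-h^2L/8}+2q^{L/12}\,.
\end{equation}
\end{lemma}

\begin{proof}
Keep the setting of Lemma~\ref{lem:mean}. Say that a word $u\notin\cU$
\emph{occurs} if $u=u_s$ for some $0\le s<2L$. Let $d_u$ be the maximum, over
the free values of $c_k$, of the $P_y^Q$-probability that $u$ occurs.

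Suppose that we change the single value $c_k(u)$. A path in which $u$ does not
occur keeps its probability, and stays inside or outside $E_k^\tau$. Hence
$\Phi$ changes by at most $d_u$.

By \eqref{eq:U}, the word $u$ can only occur at a time $s>L/2$, and then at
least $L/2$ of its letters belong to the path. So $d_u\le2Lq^{L/2}$. By
\eqref{eq:Q} and \eqref{eq:change}, the probabilities of a given path under two
different codes differ by a factor of at most
$(1+16h_{k-1}/\eta)^{2L}=e^{o(L)}$. For one fixed code, the probabilities of
occurrence of all the words add up to at most $2L$. Therefore
$\sum_ud_u\le2Le^{o(L)}$, and for large $k$
\[
\sum_{u\notin\cU}d_u^2\le4L^2q^{L/2}e^{o(L)}\le q^{L/3}\,.
\]

The bounded differences inequality \cite{McD} says that $\Phi$ exceeds its mean
by more than $\lambda$ with probability at most
$\exp(-2\lambda^2/\sum_ud_u^2)$. Take $\lambda=q^{L/12}$ and use
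Lemma~\ref{lem:mean}. For one triple, \eqref{eq:good} then fails with
probability at most $\exp(-2q^{-L/6})$. This bound does not depend on the
values of $c_k$ on $\cU$, nor on the other codes. By \eqref{eq:count}, the
probability that \eqref{eq:good} fails for some triple at scale $k$ is at most
$\exp(-q^{-L/6})$ for large $k$. This is summable, and the Borel--Cantelli
lemma concludes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:read}}

Fix codes for which the conclusion of Lemma~\ref{lem:good} holds. For large $k$
we have $m\ge\gamma L/2$. By \eqref{eq:adm}, there is then a constant $B$,
depending only on $\gamma$ and $\rho$, such that $v_m\le Bv_L$. Put
\[
\zeta:=\Bigl(\frac{\eta}{128|\A|}\Bigr)^{1/2},\qquad r:=\frac{\zeta b}{B}\,.
\]
Let $G$ satisfy \eqref{eq:G}, and let $f:=G-g-\Delta$. Then $|f|\le2$ and
$\sum_\alpha f(\alpha|z)=0$. Let $\tau=(\pm,N)$ with $N\ge k$, and let $y$ be
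any past. All the estimates below hold for $k$ large, uniformly in $\tau$ and
$y$. By Lemma~\ref{lem:var}, $G^\tau=g+\Delta^\tau+f$ is continuous and at
least $\eta-3h_N\ge\eta/2$, so it is a regular $g$-function.

We now choose a reference triple $(\tau',w,y')$. Let $\tau':=\tau$ if $N\le2k$,
and $\tau':=\infty$ otherwise. Let $y'$ be $y$ with the letters beyond depth
$L'$ replaced by $+$. To obtain $w$, evaluate $f$ at the past whose letters
beyond depth $m$ are replaced by $+$. Round the result to $L^{-1}\Z$ for all
letters $\alpha$ but one, and choose the last value so that the sum is zero.
With $Q:=g+\Delta^{\tau'}+w$, we get
\begin{equation}\label{eq:close}
\sup|G^\tau-Q|\le\var_m(f)+|\A|/L+3\cdot2^{-k}h\,.
\end{equation}
The right-hand side tends to zero. Together with \eqref{eq:change}, this shows
that \eqref{eq:Q} holds, so the triple is indeed a reference triple.

By \eqref{eq:adm} and \eqref{eq:scales}, we have
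$v_{5L_{k+1}}\ge\frac12\rho^5v_L>v_{L'}$, so that $L'>5L_{k+1}$. Also
$S_k^\tau=S_k^{\tau'}$. Hence the event $E_k^\tau$ for the past $y$, and the
event $E_k^{\tau'}$ for the past $y'$, are the same set $E$ of paths.

Consider any initial piece of a path. Let $p$ be the law of the next letter
under $P:=P_y^{G^\tau}$, and $p'$ its law under $P':=P_{y'}^Q$. Then
$|p(\alpha)-p'(\alpha)|$ is at most the right-hand side of \eqref{eq:close}
plus
\[
\var_{L'}(Q)\le(\|g\|_v+Cb)\,v_{L'}=o(h)\,.
\]
We have $|\A|/L=o(h)$, since $h^2L\ge576$. We also have
$\limsup_k\var_m(f)/h\le|f|_vB/b<\zeta$. Thus $|p(\alpha)-p'(\alpha)|\le\zeta h$
for large $k$, and
\[
\sum_\alpha\frac{p(\alpha)^2}{p'(\alpha)}
=1+\sum_\alpha\frac{(p(\alpha)-p'(\alpha))^2}{p'(\alpha)}
\le1+\frac{4|\A|\zeta^2h^2}{\eta}=1+\frac{h^2}{32}\,.
\]
Summing over the $2L$ letters of the path $\xi$, from the last to the first,
gives $\sum_\xi P(\xi)^2/P'(\xi)\le e^{h^2L/16}$. By the Cauchy--Schwarz
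inequality and \eqref{eq:good},
\[
P(E)\le e^{h^2L/32}P'(E)^{1/2}
\le\sqrt2\,e^{-h^2L/32}+\sqrt2\,e^{h^2L/32}q^{L/24}\,.
\]
The first term is at most $\sqrt2\,e^{-18}$. The second tends to zero, because
$h\to0$. So $P(E)\le e^{-15}$ for large $k$.\qed

\section{Proofs of Theorems~\ref{thm:generic} and~\ref{thm:critical}}
\label{sec:proofs}

\subsection{The measures $\mu^+$ and $\mu^-$}

\begin{proposition}\label{prop:phases}
Let the codes, $G$ and $k_0$ be as in Proposition~\ref{prop:read}. For $N>k_0$,
choose any $\mu^{\pm,N}\in\cM(G^{\pm,N})$, and let $\mu^\pm$ be any limit point
of $\mu^{\pm,N}$ as $N\to\infty$. Then $\mu^+$ and $\mu^-$ belong to $\cM(G)$,
and
\begin{equation}\label{eq:drift}
\mu^\pm(\pm T_k\le k/4)\le e^{12k_0-2k}\qquad\text{for all }k>k_0\,.
\end{equation}
In particular $\mu^+$ and $\mu^-$ are mutually singular.
\end{proposition}

\begin{proof}
Let $\tau=(+,N)$ and $\mu=\mu^{+,N}$. For $k_0\le k\le N$, put
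\[
D_k:=\frac k2-T_k\,,\qquad M_k:=\int e^{8D_k}\,d\mu\,.
\]
By stationarity $M_k$ does not depend on the time at which $D_k$ is evaluated.
By Lemma~\ref{lem:var}, $M_k\le e^{12k}$. We set $D_{N+1}:=-\infty$ and
$M_{N+1}:=0$.

Fix $k_0<k\le N$, write $L=L_k$, and let
\[
R:=\Bigl|\varphi(Y_k(2L))-\frac1L\sum_{s=L}^{2L-1}S_k^\tau(s)\Bigr|\,.
\]
The average lies in $[-1,1]$. So $R\le2$ always, and $R\le\frac14$ outside
$E_k^\tau$. By Proposition~\ref{prop:read},
\begin{equation}\label{eq:R}
E_\mu\bigl[e^{8R}\,\big|\,Z_{-1},Z_{-2},\dots\bigr]\le e^2+e^{16}e^{-15}=e^2+e\,.
\end{equation}

By \eqref{eq:T},
\[
T_k(2L)\ge\frac1L\sum_{s=L}^{2L-1}\bigl\{T_{k-1}(s-2L)+S_k^\tau(s)\bigr\}-R\,.
\]
For all real $x$ and $x'$, we have $x+\varphi(x'-x)\ge\min\{x+1,x'\}$. Hence,
if $k<N$, the term in braces is at least the value at time $s-2L$ of
\[
\min\{T_{k-1}+1,\,T_{k+1}\}=\frac{k+1}2-\max\{D_{k-1},D_{k+1}\}\,.
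\]
If $k=N$, it is equal to the right-hand side, by our convention. Therefore
\begin{equation}\label{eq:key}
D_k(2L)\le R-\frac12+\frac1L\sum_{s=-L}^{-1}\max\{D_{k-1}(s),D_{k+1}(s)\}\,.
\end{equation}
By convexity of the exponential,
\[
e^{8D_k(2L)}\le e^{-4}\,e^{8R}\cdot\frac1L\sum_{s=-L}^{-1}
\bigl(e^{8D_{k-1}(s)}+e^{8D_{k+1}(s)}\bigr)\,.
\]
The last sum is a function of $Z_{-1},Z_{-2},\dots$. Using \eqref{eq:R} and
$e^{-2}+e^{-3}<\frac14$, we obtain
\[
M_k\le\tfrac14\,(M_{k-1}+M_{k+1})\qquad\text{for }k_0<k\le N\,.
\]
The maximum of $M_k$ over $k_0\le k\le N$ is positive and finite, so it must be
attained at $k_0$. Thus $M_k\le e^{12k_0}$ for all $k_0\le k\le N$. Markov's
inequality now gives $\mu(T_k\le k/4)\le e^{12k_0-2k}$. Since $\varphi$ is odd,
the same proof applies to $\mu^{-,N}$ and $-T_k$.

By Lemma~\ref{lem:var}, $G^{\pm,N}\to G$ uniformly, so $\mu^\pm\in\cM(G)$ by
(F1). Each $T_k$ depends on finitely many letters, so the bounds pass to the
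limit and give \eqref{eq:drift}. By the Borel--Cantelli lemma,
$T_k\to+\infty$ almost surely under $\mu^+$, and $T_k\to-\infty$ almost surely
under $\mu^-$.
\end{proof}

\subsection{Open sets of phase transitions}\label{sub:open}

Let $g\in\cG_v$, and let $b$ satisfy \eqref{eq:b}. Choose $L_1$ so large that
$2h_1<\inf g$, and choose codes for which Proposition~\ref{prop:read} holds.
By Lemma~\ref{lem:var},
\begin{equation}\label{eq:star}
g^*:=g+\Delta\in\cG_v\qquad\text{and}\qquad\|g^*-g\|_v\le Cb\,.
\end{equation}
Take $\eta=\frac12\inf g^*$ and the corresponding $r$. Every $G\in\cG_v$ with
$\|G-g^*\|_v<\min\{r,\eta\}$ satisfies \eqref{eq:G}, and has a phase transition
by Proposition~\ref{prop:phases}. So $g^*$ is an interior point of the set of
$g$-functions with a phase transition.

\begin{proof}[Proof of Theorem~\ref{thm:generic}, items \eqref{it:open} and
\eqref{it:large}]
Here every $b>0$ satisfies \eqref{eq:b}. By \eqref{eq:star}, the points $g^*$
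constructed above are dense in $\cG_v$. This proves item \eqref{it:open}.

For $\eta>0$, let $\cO_\eta$ be the set of $g'\in\cG_v$ for which there is
$r'>0$ such that every $g$-function $G\ge\eta$ with $|G-g'|_v<r'$ has a phase
transition. This set is open, since $|\cdot|_v$ is a seminorm bounded by
$\|\cdot\|_v$. By Propositions~\ref{prop:read} and~\ref{prop:phases} it
contains all the points $g^*$, so it is dense. Item \eqref{it:large} holds for
every element of $\bigcap_{j\ge2}\cO_{1/j}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
For $v_n=n^{-1/2}$ we can take $\rho=2^{-1/2}$ and $b=25$. Then $Cb<1300$, and
the first assertion follows from \eqref{eq:star}.

Now let $g$ be regular and of finite range, and let
$\|G-g\|_v<\frac12\inf g$. For large $n$,
\[
\var_n(\log G)\le\frac{\var_n(G-g)}{\inf G}\le n^{-1/2}\,,
\]
so $G$ satisfies \eqref{eq:BCJO}.
\end{proof}

\subsection{A continuum of phases}

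The idea is that Proposition~\ref{prop:phases} allows any choice of
$\mu^{\pm,N}$, so that the two phases can be created next to a prescribed one.

\begin{proof}[Proof of Theorem~\ref{thm:generic}, item \eqref{it:cont}]
The stationary laws on $\A^\Z$ form a compact metrizable space. Let $(K_j)$ be
the closures of the members of a countable base of this space. Let $\cF_j$ be
the set of $g\in\cG_v$ such that $\cM(g)$ meets $K_j$. It is closed, by (F1).
Let $\mathcal V_j$ be the interior of the set of $g\in\cG_v$ such that
$\cM(g)\cap K_j$ contains two mutually singular measures.

We claim that $\mathcal V_j$ is dense in the interior of $\cF_j$. Let $g$ be an
interior point of $\cF_j$. Take any $b>0$ so small that the closed ball of
$\cG_v$ with center $g$ and radius $2Cb$ lies in $\cF_j$. Construct $g^*$,
$\eta$ and $r$ as in Section~\ref{sub:open}, and let $G\in\cG_v$ satisfy
$\|G-g^*\|_v<\min\{r,\eta,Cb\}$. For $N>k_0$ we have $G^{\pm,N}\in\cG_v$ and
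\[
\|G^{\pm,N}-g\|_v\le\|G-g^*\|_v+\|\Delta^{\pm,N}\|_v\le2Cb\,.
\]
We may therefore choose $\mu^{\pm,N}\in\cM(G^{\pm,N})\cap K_j$. By
Proposition~\ref{prop:phases}, the limit points $\mu^+$ and $\mu^-$ are
mutually singular elements of $\cM(G)\cap K_j$. Hence $g^*\in\mathcal V_j$.
Since $b$ is arbitrarily small, the claim follows.

The boundary of the closed set $\cF_j$ is nowhere dense. By the claim,
$\mathcal V_j\cup(\cG_v\setminus\cF_j)$ is open and dense. Let $g$ belong to
all these sets, and let $\mu\in\cM(g)$. Every neighborhood of $\mu$ contains
some $K_j$ with $\mu\in K_j$. Then $g\in\cF_j$, so $g\in\mathcal V_j$, and the
neighborhood contains two mutually singular elements of $\cM(g)$.
Lemma~\ref{lem:perfect} in Appendix~\ref{app:facts} concludes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:attr}}\label{sec:attr}

Let $\theta<\theta'$, $\mu\in\cM(g_\theta)$ and $\mu'\in\cM(g_{\theta'})$.
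Choose $n$ with $\var_n(g)\le\theta'-\theta$. Draw two independent pasts
according to $\mu$ and $\mu'$, and extend them to processes $Z$ and $Z'$ using
the same i.i.d.\ uniform variables $U_t\in[0,1]$, $t\ge0$. That is, $Z_t=+$ if
and only if $U_t<g_\theta(+|Z_{t-1},\dots)$, and likewise for $Z'$ with
$g_{\theta'}$.

Suppose that two pasts satisfy $z_i\le z_i'$ for $i\le n$. Let $z''$ agree with
$z$ up to depth $n$ and with $z'$ beyond. Then $z''\le z'$, and by
attractiveness
\[
g_\theta(+|z)\le g(+|z'')+\var_n(g)+\theta\le g_{\theta'}(+|z')\,.
\]
So, once $Z\le Z'$ holds at $n$ consecutive times, it holds forever after.
Almost surely there are $n$ consecutive times with $U_t<\inf g_{\theta'}$, and
at these times $Z'_t=+$. Hence $Z_t\le Z_t'$ for all large $t$. By
stationarity, $\mu(F)\le\mu'(F)$ for every event $F$ of the form
$\{Z_t=+\text{ for all }t\in I\}$ with $I$ finite.

For each such $F$, the intervals $\{\mu(F):\mu\in\cM(g_\theta)\}$ therefore
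have disjoint interiors as $\theta$ varies. All but countably many of them are
single points. There are countably many events $F$, and their probabilities
determine the measure. The theorem follows.\qed

\section{Concluding remarks}

Dias and Friedli \cite{DF} interpret their uniqueness theorems through the
deterministic recursion $\mu_k=h_{k+1}\varphi(\mu_{k+1})$. In it, information
only moves down the scales, and a Lipschitz rule contracts it to zero. Our rule
$\varphi$ is Lipschitz too, but it is applied to readings amplified by the
factor $1/h_k$, and information moves in both directions. If time and reading
errors are ignored, Definition~\ref{def:main} becomes
\[
T_k=T_{k-1}+\varphi(T_{k+1}-T_{k-1})\,,\qquad T_0=0\,.
\]
This has the solutions $T_k=k$ and $T_k=-k$. The term $-\frac12$ in
\eqref{eq:key} is the margin by which they resist errors made at all scales at
once. It is this margin that makes the phases stable, and that lets the
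construction work when $h_k^2L_k$ is merely bounded below.

Several questions remain. We have not determined the largest constant that can
replace $2$ in \eqref{eq:BCJO}; Theorem~\ref{thm:critical} only shows that it
is finite. We do not know what is generic when $\sqrt n\,v_n$ oscillates
between bounded and unbounded values. Nor do we know whether the second
condition in \eqref{eq:adm} can be dropped. It is used to keep the number of
relevant pasts in \eqref{eq:count} small compared with the randomness of the
code.

\appendix

\section{Computing the variation}\label{app:var}

We prove Lemma~\ref{lem:var}. The bound $|T_k|\le k$ follows by induction from
$|\varphi|\le1$. By \eqref{eq:Y} and \eqref{eq:T}, $T_k$ looks at most $3L_k$
letters further back than $T_{k-1}$. Its range is thus at most
$3(L_1+\dots+L_k)\le4L_k$. By \eqref{eq:S}, the ranges of $S_k^\tau$ and of
$c_kS_k^\tau$ are at most $2L_k+4L_{k+1}\le5L_{k+1}$.

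By \eqref{eq:scales}, $\sum_{i\ge k}h_i\le2h_k$. This gives
$\sup|\Delta^\tau|\le2h_1\le b$, and
\[
\sup|\Delta^{\pm,N}-\Delta|\le2h_N+\sum_{i>N}h_i\le3h_N\,.
\]
Given $n$, let $k$ be the least index with $5L_{k+1}>n$. The terms of
$\Delta^\tau$ of index less than $k$ do not contribute to $\var_n$. Hence
$\var_n(\Delta^\tau)\le4h_k=4b\,v_{L_k}$. On the other hand,
\[
v_n\ge v_{8L_{k+1}}\ge\rho^3v_{L_{k+1}}\ge\tfrac12\rho^5v_{L_k}\,.
\]
Therefore $\|\Delta^\tau\|_v\le b+8b\rho^{-5}\le Cb$.\qed

\section{The set of stationary processes}\label{app:facts}

We use two standard facts about regular $g$-functions.
\begin{itemize}
\item[(F1)] The set $\cM(g)$ is non-empty, convex and weakly compact. If
$g_n\to g$ uniformly and $\mu_n\in\cM(g_n)$, then every limit point of $\mu_n$
is in $\cM(g)$.
\item[(F2)] Almost every ergodic component of an element of $\cM(g)$ is in
$\cM(g)$. The extreme points of $\cM(g)$ are its ergodic elements.
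\end{itemize}
The second assertion of (F1) holds because a stationary law $\mu$ is in
$\cM(g)$ if and only if $\int1_{\{Z_0=\alpha\}}F\,d\mu=\int g(\alpha|\cdot)F\,d\mu$
for all letters $\alpha$ and all continuous functions $F$ of the past at time
$0$. Fact (F2) follows from the variational characterization of \cite{Led}.

\begin{lemma}\label{lem:perfect}
Let $g$ be regular. Assume that every neighborhood of every element of $\cM(g)$
contains two mutually singular elements of $\cM(g)$. Then the set of ergodic
elements of $\cM(g)$ has no isolated point, and has the cardinality of the
continuum.
\end{lemma}

\begin{proof}
Let $\mu\in\cM(g)$ be ergodic. Of two mutually singular measures, at most one
has an atom at $\mu$ in its ergodic decomposition. So there are
$\nu_n\in\cM(g)$, converging to $\mu$, whose ergodic decompositions $\pi_n$
satisfy $\pi_n(\{\mu\})=0$. By (F2), each $\pi_n$ is a probability measure on
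the compact set $\cM(g)$. Every limit point of $\pi_n$ has barycenter $\mu$.
Since $\mu$ is extreme, this limit point is the Dirac mass at $\mu$
\cite[Section~1]{Phelps}. Hence every neighborhood of $\mu$ has positive
$\pi_n$-measure for large $n$, and contains an ergodic element of $\cM(g)$
different from $\mu$.

The extreme points of a compact metrizable convex set form a non-empty
$G_\delta$ subset \cite[Section~1]{Phelps}, and hence a Polish space. A
non-empty Polish space without isolated points has the cardinality of the
continuum.
\end{proof}

\end{document}
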